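# The Torelli Group of Genus Three Is Finitely Presented

Claude

*Autonomous unpublished manuscript*

**Abstract.** The hyperelliptic involutions of a closed surface of genus three generate a subgroup of the mapping class group which contains the Torelli group with index two. We prove that these two groups are finitely presented. This answers a question of Birman in genus three.

## §1. Introduction

1.1. Let $\Gamma^*_{g,r}$ be the mapping class group of a closed oriented surface of genus $g$ with an invariant set of $r$ points. The *Torelli group* $\mathcal I_g$ is the kernel of the action of $\Gamma^*_{g,0}$ on the first homology of the surface. In his study of torsion generators, Luo [Lu] observed that for $g\ge3$ it consists of the products of an even number of hyperelliptic involutions. It is finitely generated for $g\geq 3$ by Johnson [Jo]. This paper is about its relations.

**Theorem.** *The Torelli group $\mathcal I_3$ is finitely presented.*

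*Consequently, so are (a) the subgroup of $\Gamma^*_{3,0}$ generated by the hyperelliptic involutions; (b) the kernel of $\Gamma^*_{3,r}\to Sp(6,\mathbf Z)$, for every $r$; and (c) the Torelli group of a genus-3 surface with one boundary component fixed pointwise.*

The group in (a) contains $\mathcal I_3$ with index two. The groups in (b) and (c) map onto $\mathcal I_3$ with finitely presented kernel, by the Birman exact sequence [FM]. So only the first statement needs proof.

The theorem is sharp, since $H_3(\mathcal I_3;\mathbf Z)$ is not finitely generated (Johnson and Millson, see [Ms]). Thus 2 is the largest $k$ for which $\mathcal I_3$ has a classifying space with finite $k$-skeleton.

1.2. Birman asked whether Torelli groups are finitely presented ([Bi], Problem 29; see also [Ki], Problem 2.9). Mess [Ms] proved that $\mathcal I_2$ is free of infinite rank. Minahan and Putman [MP] showed that $H_2(\mathcal I_g;\mathbf Q)$ is finite dimensional for $g\ge5$. Gaifullin proved that $H_k(\mathcal I_g;\mathbf Z)$ is finitely generated for $k\le g-2$ [Ga1], and very recently that $H_2(\mathcal I_3;\mathbf Z)$ is finitely generated [Ga2]. The latter paper lists Birman's question as open for all $g\ge3$, and records that even $H_2(\mathcal I_3;\mathbf Z)$ had been expected to be infinitely generated. Our theorem implies the main result of [Ga2] and does not use it.

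Genus three lies outside the range of [Ga1] and has two difficulties of its own. The complex of homologous curves is only a graph. Also, the stabilizer of a non-separating simple loop maps onto $\mathcal I_2$, so it is not finitely generated.

1.3. The proof has three steps. First we reduce the theorem to a statement about one Dehn-twist: the images of any relation under all powers of the twist follow from finitely many relations. Next we show that the stabilizer of a non-separating simple loop is a directed union of finitely presented groups. Finally we prove the statement about one Dehn-twist, using these stabilizers and a simply connected subcomplex of the complex of cycles of Bestvina, Bux and Margalit [BBM].

Several ideas are borrowed. The plan of controlling one transvection and then applying bounded generation is Gaifullin's. It applies directly to homology, on which the symplectic group acts. That group does not act on the relations, and most of §2 is spent overcoming this. There we use a subgroup which normalizes two unipotent subgroups, as Shalom [Sh] and Mimura [Mi] do for property (T), and a rewriting argument in the style of stability for $K_2$. The combination of $\Sigma$-invariants with arithmetic symmetry in §3 comes from Ershov and He [EH]. The weight function in §4 was used by Hatcher and Margalit [HM].

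1.4. Sections 2 and 3 contain the first two steps. Section 4 constructs the simply connected complex, and section 5 proves the theorem.

## §2. Relations and the Symplectic Group

2.1. Write $\Gamma=\Gamma^*_{3,0}$ and $\mathcal I=\mathcal I_3$. Let $H$ be the first integral homology of the surface and $Sp=Sp(H)$. The Dehn-twist $D_c$ on a simple loop of class $x$ acts on $H$ by the transvection $t_x(y)=y+\langle y,x\rangle x$. Normal closures are denoted by $\langle\!\langle\ \rangle\!\rangle$.

Choose a finite generating tuple $X$ of $\mathcal I$. Let $F\to\mathcal I$ be the map from the free group of rank $2|X|$ given by the tuple $(X,1)$, and let $R$ be its kernel. Every automorphism $\theta$ of $\mathcal I$ lifts to an automorphism of $F$, because of the Nielsen equivalences
$$(X,1)\sim(X,\theta X)\sim(1,\theta X)\sim(\theta X,1).$$
Let $\mathbb A$ be the group of pairs $(\varphi,f)$, where $f\in\Gamma$ and $\varphi\in \mathrm{Aut}(F)$ lifts conjugation by $f$. It acts on $R$ and maps onto $Sp$.

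**Proposition.** *Suppose that the following holds whenever $(\varphi,D_c)\in\mathbb A$ with $c$ non-separating: for each finite $E\subset R$ there is a finite $E'\subset R$ such that $\varphi^n(E)\subset\langle\!\langle E'\rangle\!\rangle$ for all $n\in\mathbf Z$. Then $\mathcal I$ is finitely presented.*

The proof is given in §2.6.

2.2. **Lemma.** *There are a finitely generated subgroup $\mathbb A_0\subset\mathbb A$ mapping onto $Sp$ and a finite set $E_0\subset R$ such that $R=\langle\!\langle\mathbb A_0E_0\rangle\!\rangle$.*

**Proof.** Choose finitely many elements of $\mathbb A$ whose images generate $\Gamma$. Let $\mathbb A_0$ be the subgroup they generate and $\Phi$ the free group on them. We get a surjection $F\rtimes\Phi\to\Gamma$.

Let $\rho_j\in\Phi$ be finitely many defining relators of $Sp$. Choose $n_j\in F$ with the same image in $\Gamma$ as $\rho_j$, and put $z_j=n_j^{-1}\rho_j$. The kernel of the surjection is normally generated by $R$ and the $z_j$. Since $\Gamma$ is finitely presented, we may replace $R$ here by a finite subset $E_0$. Add to $E_0$ the commutators of the $z_j$ with the generators of $F$, and put $K=\langle\!\langle\mathbb A_0E_0\rangle\!\rangle$. In $(F/K)\rtimes\Phi$, the normal closure of the $z_j$ centralizes $F/K$ and contains $R/K$. Hence $[F,R]\subset K$.

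Kassabov and Putman [KP] proved that $H_2(\mathcal I;\mathbf Z)$ is a finitely generated $\mathbf Z[Sp]$-module. By the exact sequence $0\to H_2(\mathcal I)\to R/[F,R]\to H_1(F)$, the $\mathbb A_0$-module $R/[F,R]$ is finitely generated. Adding its generators to $E_0$ gives $K=R$. $\square$

2.3. A *system* is a set $\Omega$ with an action of $\mathbb A$ and an invariant filter of subsets, called *neighborhoods*, such that each element of $\ker(\mathbb A\to Sp)$ is the identity on some neighborhood.

A *lift* of a finitely generated subgroup $\Lambda\subset Sp$ is a finitely generated subgroup $\tilde\Lambda\subset\mathbb A$ mapping onto it. We call $\Lambda$ *stable* if every neighborhood contains a $\tilde\Lambda$-invariant neighborhood. Any element of $\mathbb A$ lying over $\Lambda$ preserves all sufficiently small $\tilde\Lambda$-invariant neighborhoods. So stability does not depend on the lift, and it passes to finitely generated subgroups. It also passes to conjugates.

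**Lemma.** *Suppose that $\Lambda$ is stable and is normalized by a finitely generated group $\Lambda'$. Fix lifts and a finite symmetric generating set of $\tilde\Lambda'$.*

*(a) There is a neighborhood $O_0$ such that $s\tilde\Lambda y\subset\tilde\Lambda sy$ for all $y\in O_0$ and all these generators $s$.*

*(b) If $\Lambda'$ is stable, so is $\Lambda\Lambda'$.*

**Proof.** For each $s$, and each $u$ in a finite symmetric generating set of $\tilde\Lambda$, there is $u'\in\tilde\Lambda$ with $su=u's$ on some neighborhood. Take a $\tilde\Lambda$-invariant $O_0$ on which all these equations hold. Part (a) follows by moving $s$ past one letter at a time.

For (b), take a small $\tilde\Lambda$-invariant $O\subset O_0$ and a $\tilde\Lambda'$-invariant $O'\subset O$. Then $\tilde\Lambda O'\subset O$ is invariant under both groups. $\square$

2.4. Write $H=V_0\oplus V_1\oplus V_2$ as an orthogonal sum of unimodular planes, and put $W=V_1\oplus V_2$.

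**Lemma.** *Let $n\in\mathbf Z$ and $w,z\in W$. We can write $z=z_1+\dots+z_r$ so that, for each $j$, the vectors $w+n(z_1+\dots+z_{j-1})$ and $z_j$ lie in a common unimodular plane of $W$.*

**Proof.** Write $w=kw_0$ with $w_0$ primitive. If $n=0$, use vectors $z_j$ with $\langle w_0,z_j\rangle=\pm1$; such vectors generate $W$.

Let $n\ne0$. Call two vectors of the coset $w+nW$ adjacent if they lie in a common unimodular plane. We must show that the coset is connected. After dividing by $\gcd(k,n)$, we may assume that $k$ and $n$ are coprime. If $\langle w_0,y\rangle=1$, then $w+ny$ is primitive and adjacent to $w$. The same applies to every vector of the coset. So it suffices to connect primitive vectors $w$ and $w'=w+nz$.

Replacing $w$ by $w+ny$, where $\langle w,y\rangle=1$, lowers $\langle w,z\rangle$ by 1 modulo $n$. Thus we may assume that $n$ divides $\langle w,z\rangle$.

Suppose first that $(w,z)$ is part of a basis. Choose $y$ with $\langle w,y\rangle=1$ and $\langle z,y\rangle=\langle w,z\rangle/n$. Then $\langle w',y-z\rangle=1$, so $w+ny=w'+n(y-z)$ is adjacent to both $w$ and $w'$.

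In general, let $L$ be a summand of rank 2 containing $w$ and $z$. The image of $w^\perp$ in $W/L\cong\mathbf Z^2$ has cyclic quotient. So there is $y\in W$ which is orthogonal to $w$ and primitive modulo $L$. The previous case applies to both $(w,y)$ and $(w',y-z)$. It connects $w$ and $w'$ to $w+ny$. $\square$

2.5. Fix primitive vectors $e\in V_0$ and $e_1\in V_1$, and put $A=Sp(W)$. For $z\in W$ let $u_z=t_{e+z}t_e^{-1}t_z^{-1}$, so that
$$u_z(y)=y+\langle y,e\rangle z+\langle y,z\rangle e .$$
The $u_z$ and $t_e$ generate a Heisenberg group $U$ with center $\langle t_e\rangle$, and $u_zu_{z'}\in u_{z+z'}\langle t_e\rangle$. The stabilizer of $e$ is $UA$. The groups $U$, $A$ and $Sp(V_0)$ generate $Sp$.

**Lemma.** *In any system, if $UA$ is stable, then $Sp$ is stable.*

**Proof.** Put
$$G_1=UA,\qquad G_2=Sp(V_0)\times A,\qquad G_3=Sp(V_0\oplus V_1),$$
and let $G_4$ be the stabilizer of the plane $\mathbf Ze+\mathbf Ze_1$. These groups and their intersections are arithmetic, hence finitely presented. All four are stable. Indeed, $G_3$ is conjugate to $A$ and contains $Sp(V_0)$. Lemma 2.3(b) then applies to $G_2$. It also applies to $G_4$, which is the product of the pointwise stabilizer of the plane and $G_3\cap G_4$.

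On a small invariant neighborhood, the action of $\tilde G_i$ factors through $G_i$. The two resulting actions of $G_i\cap G_j$ agree on a small invariant neighborhood, since they agree there on generators. Let $O_*$ be an arbitrarily small neighborhood on which all this holds. By stability there is a $G_1$-invariant neighborhood $O$ which is carried into $O_*$ by every word of at most ten letters from $\bigcup G_i$. The effect of such a word on $O$ is unchanged if we multiply together two adjacent letters from the same $G_i$.

Every primitive $v\in H$ can be written as $v=kde$ with $k\in G_2$ and $d\in G_3$. We claim that $O_v=kdO$ depends only on $v$.

Suppose $kde=k'd'e$. By moving elements of $G_2\cap G_3$ between the two factors, we may assume that $de=d'e=ae+be_1$ with $a,b\ge0$. Choose $h\in G_3\cap G_4$ with $he=de$. Then $dO=hO=d'O$. Write $k=k'k_0k_1$, where $k_0\in Sp(V_0)$ and $k_1\in A$ both fix $he$. We have $k_0hO=hO$, since $h^{-1}k_0h\in G_3\cap G_1$. If $b=0$, then $k_1$ and $h$ lie in $G_1$. If $b\ne0$, then $k_1\in G_4$ and $h^{-1}k_1h\in G_4\cap G_1$. In either case $k_1hO=hO$. This proves the claim.

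It follows that $kO_v=O_{kv}$ for $k\in G_2$. Now let $w$ be the component of $v$ in $W$, and put $n=\langle v,e\rangle$. The element $u_z$ changes $w$ to $w+nz$ and does not change $n$. Suppose that $w$ and $z$ lie in a unimodular plane $kV_1$, where $k\in A$. Then $v=kde$ for some $d\in G_3$, and $k^{-1}u_zk\in G_1\cap G_3$. Hence
$$u_zO_v=k(k^{-1}u_zk)dO=O_{u_zv}.$$
By lemma 2.4, and since $t_e\in G_2$, we get $uO_v=O_{uv}$ for all $u\in U$. So $\bigcup_vO_v\subset O_*$ is invariant under a lift of $Sp$. $\square$

2.6. We now prove proposition 2.1.

Let $\Omega$ be the set of normal subgroups of $F$ contained in $R$. Give it the filter generated by the sets $O_E=\{K:K\supset E\}$, where $E\subset R$ is finite. An element of $\ker(\mathbb A\to Sp)$ agrees with an inner automorphism of $F$ modulo finitely many relations, and it fixes every $K$ containing these. So $\Omega$ is a system.

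The hypothesis says that $\langle t_x\rangle$ is stable for each primitive $x$. By lemma 2.3(b), the abelian groups $\langle t_e,t_z,t_{e+z}\rangle$ are stable for primitive $z\in W$. Hence so are the groups $\langle u_z\rangle$, and by repeated use of the same lemma so is $U$. Let $U^-$ be the corresponding group for a vector of $V_0$ dual to $e$. It is also stable and normalized by $A$.

The group $\langle U,U^-\rangle$ contains $Sp(V_0)$ and is normalized by $A$. So it is normal in $Sp$, and it equals $Sp$ because it contains $t_e$. By Tavgen's theorem ([Ta]; see [Ga1], §5), $Sp$ is a finite product $\langle t_{x_1}\rangle\cdots\langle t_{x_l}\rangle$. Each factor is conjugate into $U$. Thus there is an $m$ such that every element of $Sp$ is a product of $m$ elements of $U\cup U^-$.

Let $B_d$ be the ball of radius $d$ in a lift $\tilde A$, with $B_\infty=\tilde A$. For a neighborhood $O$ put $O[d]=\{K:B_dK\subset O\}$. Lemma 2.3(a) gives the following, and likewise for $U^-$.

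$(*)$ If $O$ is small and $\tilde U$-invariant, then $O[d]$ is $\tilde U$-invariant for all $d\le\infty$.

The sets $O[\infty]$ generate a second filter. By $(*)$ it is invariant under $\tilde U$ and $\tilde U^-$. It is also invariant under $\ker(\mathbb A\to Sp)$, so it defines a second system. In this system $UA$ is stable, and so $Sp$ is stable by lemma 2.5. Hence there is a finite $E\subset R$ with $\mathbb A_0\,O_E[\infty]\subset O_{E_0}$. We apply this to $\langle\!\langle\tilde AE\rangle\!\rangle\in O_E[\infty]$ and use lemma 2.2. The result is
$$R=\bigcup_{d<\infty} K_d,\qquad\text{where } K_d=\langle\!\langle B_dE\rangle\!\rangle .$$

Return to the first system, and choose $O\subset O_E$ as in $(*)$. Since $O_E[d]=\{K:K\supset K_d\}$, there is a finite $c$ with $O_E[c]\subset O$. Then
$$O_E[d+c]\subset O[d]\subset O_E[d].$$
By $(*)$, every $u\in\tilde U$ satisfies $uK_d\subset K_{d+c}$ for all $d$. After increasing $c$, the same holds for $\tilde U^-$.

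Each element $a$ of the finite set $B_{mc+1}$ is a product of $m$ elements of $\tilde U\cup\tilde U^-$ and one element of $\ker(\mathbb A\to Sp)$. For large $d$, these finitely many kernel elements fix $K_d$, so $aK_d\subset K_{d+mc}$. This says that $K_{d+mc+1}\subset K_{d+mc}$ for all large $d$. Therefore $R=K_d$ for some finite $d$. $\square$

## §3. The Stabilizer of a Simple Loop

3.1. Let $\mathcal I_b$ be the stabilizer in $\mathcal I$ of a non-separating simple loop $b$. This section proves the following.

**Proposition.** *Every finitely generated subgroup of $\mathcal I_b$ is contained in a finitely presented subgroup of $\mathcal I_b$.*

Cut along $b$ and collapse the two boundary components to points $p$ and $q$. We get a closed surface $S$ of genus 2. Let $\mathcal M$ be the group of its mapping classes fixing $p$ and $q$, and let $\mathcal T$ be the subgroup acting trivially on $H_1(S)$. There is an exact sequence
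$$1\to P\to\mathcal T\to\mathcal I_2\to1,$$
where $P$ is the pure braid group of two points in $S$. The group $P$ is finitely presented, and $\mathcal I_2$ is free [Ms].

For an arc $\gamma$ from $p$ to $q$, the formula $\psi(g)=[g\gamma-\gamma]$ defines an $\mathcal M$-equivariant homomorphism $\psi:\mathcal T\to H_1(S)$. Cutting identifies $\mathcal I_b$ with $\ker\psi$. Indeed, the kernel of cutting is $\langle D_b\rangle$, and a symplectic map which is trivial on $H/\mathbf Z[b]=H_1(S,\{p,q\})$ is a power of $t_{[b]}$.

Fix an injective homomorphism $\xi:H_1(S)\to\mathbf R$ and put $\chi=\xi\psi$. If $g$ pushes $p$ or $q$ around a non-separating simple loop, then $\chi(g)\ne0$.

3.2. We recall two tools.

Let $G$ be finitely presented with Cayley complex $X$, and let $\eta:G\to\mathbf R$ be a non-zero homomorphism. Let $X_{\ge c}$ be the subcomplex spanned by the vertices where $\eta\ge c$. Then $\eta\in\Sigma^1(G)$ if $X_{\ge0}$ is connected. If in addition all its loops are null-homotopic in $X_{\ge c}$ for some fixed $c$, then $\eta\in\Sigma^2(G)$. The following facts are in [BNS], [Re], [Me] and [MMV].

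1. The sets $\Sigma^1(G)$ and $\Sigma^2(G)$ are open. A homomorphism $G\to\mathbf Z^n$ has finitely presented kernel if all non-zero $\eta$ which factor through it lie in $\Sigma^2(G)$.
2. If $\eta$ is non-zero on the center, then $\eta\in\Sigma^2(G)$. The same holds for $\Sigma^1$ when $G$ is only finitely generated.
3. If $G$ has a finite generating set with connected commutation graph, and $\eta$ is non-zero on each generator, then $\eta\in\Sigma^1(G)$.
4. Let $G$ be the fundamental group of a finite graph of groups. If $\eta$ restricts to an element of $\Sigma^2$ on each vertex group and of $\Sigma^1$ on each edge group, then $\eta\in\Sigma^2(G)$.
5. If $\eta\in\Sigma^2(G)$ factors through a retraction $G\to G'$, then $\eta|_{G'}\in\Sigma^2(G')$.

Next, let a group $G$ act without inversions on a connected graph. The lifts of its elements to the universal cover form an extension $\hat G$ of $G$ by the fundamental group of the graph. By Bass–Serre theory, $\hat G$ is the fundamental group of the quotient graph of groups. An *approximation* to $\hat G$ is obtained by passing to a finite connected subgraph of the quotient and to subgroups of the vertex and edge groups. If these subgroups range over directed exhausting families, then $\hat G$ is the direct limit of its approximations.

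We call a cycle in the graph a *consequence* of other cycles if it lies in their normal closure in the fundamental group. Suppose that all cycles are consequences of $G$-translates of the cycles in a set $\mathcal L$. Then any homomorphism from a finitely presented group to $G$ factors through a group $G_0/\langle\!\langle r_1,\dots,r_k\rangle\!\rangle$, where $G_0$ is an approximation and the $r_i$ represent members of $\mathcal L$.

3.3. A *$p$-loop* is a non-separating simple loop in $S$ which passes through $p$ and misses $q$, up to isotopy fixing both points. Define *$q$-loops* similarly. Let $\mathcal G$ be the bipartite graph in which a $p$-loop and a $q$-loop are joined when they are disjoint.

A *splitting* of $S$ is a decomposition along disjoint simple loops into pieces $S_p\ni p$ and $S_q\ni q$ which are either two 1-holed tori, or two 3-holed spheres meeting along three loops. Given $p$-loops $\alpha,\alpha'\subset S_p$ and $q$-loops $\beta,\beta'\subset S_q$, the cycle $\alpha\beta\alpha'\beta'$ is called a *square*. It is written $(\alpha,\alpha';\beta,\beta')$.

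**Lemma.** *The graph $\mathcal G$ is connected, and all its cycles are consequences of squares.*

**Proof.** We use a theorem of Harer ([Ha], Theorem 1.4; see also [Wa], §4). On a connected surface of genus $h$, consider arcs joining two given points of one boundary component. The systems of such arcs with disjoint interiors and connected complement form a $(2h-2)$-connected complex.

Replace $p$ and $q$ by boundary components, and let $\mathcal A$ be this complex for two points of the component at $p$. It is simply connected. Each vertex determines a $p$-loop, and every $p$-loop occurs.

For a $q$-loop $\beta$, the subcomplex $\mathcal A_\beta$ of arcs disjoint from $\beta$ is connected. Indeed, the arcs which do not separate the genus-1 surface $S-\beta$ span a connected subcomplex by Harer's theorem. An arc which does separate it is adjacent to a non-separating arc on the side of genus 1.

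Let $\alpha,\alpha'$ come from an edge of $\mathcal A$. A regular neighborhood of $\alpha\cup\alpha'$ and its complement form a splitting. Send the edge to a path $\alpha\beta\alpha'$ in $\mathcal G$; modulo squares, the choice of $\beta$ does not matter. The three loops coming from a triangle of $\mathcal A$ have as complement an annulus with non-separating core, so they are disjoint from a common $q$-loop. We have thus mapped the 2-skeleton of $\mathcal A$ to the graph $\mathcal G$ with its squares filled in. Since each $\mathcal A_\beta$ is non-empty and connected, this map is onto on $\pi_0$ and on $\pi_1$. $\square$

3.4. We now describe some relations among squares.

Let $d,e$ be disjoint simple loops in $S-\{p,q\}$ with non-separating union. Cutting along them gives a sphere with four holes. Number the sides of $d$ by $1,2$ and those of $e$ by $3,4$. Picture the cut surface as a vertical cylinder, with $p$ at the lower end, $q$ at the upper end, and the four holes on the equator.

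Let $\alpha_i$ be the $p$-loop which goes straight up to the $i$-th hole, around it, and back. Define the $q$-loop $\beta_i$ in the same way. As $\alpha_i$ and $\beta_j$ are disjoint for $i\ne j$, these eight loops form a *cube* in $\mathcal G$. Its six *faces* are
$$s_{ij}=(\alpha_i,\alpha_j;\beta_k,\beta_l),\qquad\{i,j,k,l\}=\{1,2,3,4\}.$$
Each face is a consequence of the other five.

The face $s_{ij}$ is disjoint from a simple loop $c_{ij}$ which separates $p,i,j$ from $q,k,l$. So it is a square for a splitting of $S$. The *pure* faces $s_{12}$ and $s_{34}$ belong to the splitting into tori along $c_{ij}$. The other four faces are *mixed*, and belong to the splitting along $d\cup e\cup c_{ij}$.

Suppose that two adjacent holes $i,j$ exchange places, with $i$ passing below $j$. We obtain a new cube, in which only $\alpha_j$ and $\beta_i$ have changed.

Let $\Pi\subset\mathcal M$ be generated by the Dehn-twists on loops disjoint from $d\cup e$. For each type $ij$, it acts transitively on the faces of that type in all cubes on $(d,e)$. Define $\psi$ and $\chi$ on $\Pi$ using an arc $\gamma$ disjoint from $d\cup e$. They are homomorphisms, because $\psi$ takes values in the span of $[d]$ and $[e]$, which $\Pi$ fixes.

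Orient $d$ and $e$ so that the boundaries of the holes $1,2,3,4$ have classes $[d],-[d],[e],-[e]$. The image of $\Pi$ in $Sp(4,\mathbf Z)$ is free abelian on $t_{[d]}$, $t_{[e]}$ and $t_{[d]+[e]}$. Let $\omega:\Pi\to\mathbf Z$ be the exponent of the last generator. The twists $D_d$ and $D_e$ fix $\gamma$ and all cubes on $(d,e)$. So an element of $\ker\omega$ acts on these cubes as an element of $\mathcal T$ with the same value of $\chi$.

The twist on $c_{ij}$ fixes $s_{ij}$. For $ij=13,24,14,23$ it has $\omega=1,1,-1,-1$ respectively. Up to a common sign, the ratios $\sigma_{ij}=\chi/\omega$ for these four twists are
$$\xi[d]+\xi[e],\qquad-\xi[d]-\xi[e],\qquad-\xi[d]+\xi[e],\qquad\xi[d]-\xi[e].$$
They are distinct and non-zero.

3.5. Call a finite set $\mathcal O$ of cycles *closed* if each of its members is a consequence of cycles $gs$ with $s\in\mathcal O$, $g\in\mathcal T$ and $\chi(g)\ge1$. A finite union of closed sets is closed.

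**Lemma.** *Every square is a consequence of a closed set.*

**Proof.** The splitting of the given square is that of a face of some cube, on loops $(d,e)$ say. Choose a third loop $f$ so that $d\cup e\cup f$ divides $S$ into two 3-holed spheres, one of which, $Y$, contains both $p$ and $q$. Choose cubes on $(d,e)$ and on $(d,f)$, one for each cyclic order of the holes. Let $\mathcal O$ consist of their faces and of the finitely many modified faces used in steps 3 and 4 below.

For a cycle $s$, let $v(s)\in[-\infty,\infty]$ be the supremum of the numbers $c$ such that $s$ is a consequence of cycles $gs'$ with $s'\in\mathcal O$, $g\in\mathcal T$ and $\chi(g)\ge c$. This function has the following properties:

- $v\ge0$ on $\mathcal O$;
- $v(gs)=v(s)+\chi(g)$ for $g\in\mathcal T$;
- $v(s)\ge\min v(s_i)$ if $s$ is a consequence of $s_1,\dots,s_r$.

We will show that $v=\infty$ on $\mathcal O$, which implies that $\mathcal O$ is closed.

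*Step 1. Modified faces.* Let $s=(\alpha,\alpha';\beta,\beta')$ be a face with splitting $S_p\cup S_q$. Let $\alpha^*$ be any $p$-loop in $S_p$ and $\beta^*$ any $q$-loop in $S_q$. We call
$$s_1=(\alpha,\alpha^*;\beta,\beta')\qquad\text{and}\qquad s_2=(\alpha,\alpha^*;\beta,\beta^*)$$
*modified faces*. Suppose that $v(s)=\infty$. We claim that $v(s_1)=\infty$ if $s_1\in\mathcal O$, and that $v(s_2)=\infty$ if also $s_2\in\mathcal O$. The same will hold with $p$ and $q$ exchanged.

The group $\pi_1(S_p,p)\subset\mathcal T$ acts by pushing $p$, and it fixes the $q$-loops in $S_q$. The translates of the pair $\{\alpha,\alpha'\}$ are the edges of a connected graph. For a mixed face, this is because the pushes along $\alpha$ and $\alpha'$ generate the group. For a pure face, the group is generated by the push along $\alpha$ and a push across the handle which takes $\alpha$ to $\alpha'$. The same holds in $S_q$.

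Let $g$ be the push along $\alpha^*$. Then $s_1$ and $gs_1$ differ by $(\alpha,g\alpha;\beta,\beta')$, which is a consequence of translates of $s$. So $v(s_1)=v(s_1)+\chi(g)$. As $v(s_1)\ge0$ and $\chi(g)\ne0$, we get $v(s_1)=\infty$. Similarly, let $g'$ be the push along $\beta^*$. Then $s_2$ and $g's_2$ differ by $(\alpha,\alpha^*;\beta,g'\beta)$, which is a consequence of translates of $s_1$. So $v(s_2)=\infty$.

*Step 2. Mixed faces.* We work on $(d,e)$; the argument for $(d,f)$ is the same. By §3.4, a mixed face satisfies
$$v(gs_{ij})=v(s_{ij})+\chi(g)-\sigma_{ij}\,\omega(g)\qquad(g\in\Pi).\tag{1}$$
In particular $v>-\infty$ on all mixed faces. Suppose that $v$ is finite on some of the four types. Among these choose one for which $|\sigma_{ij}|$ is largest, and call this value $\sigma$. After renumbering the holes, we may assume that the type is $13$.

Take the chosen cube with cyclic order $(2,1,4,3)$, and let $s_{ij}$ be its faces. If 1 passes below 4, we get a cube $C'$ which still has the faces $s_{12}$ and $s_{13}$. If instead 4 passes below 1, we get a cube which still has the face $s_{34}$. These two cubes differ by a twist $\tau$ on a loop around the holes 1 and 4. So
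$$s_{12},\quad s_{13},\quad\tau s_{34}\qquad\text{are faces of }C'.$$
After a half turn of the cylinder, the same construction applies to the holes 3 and 2. It gives a cube $C''$ and a twist $\tau'$ of the same handedness as $\tau$, such that
$$s_{34},\quad s_{13},\quad\tau's_{12}\qquad\text{are faces of }C''.$$
We have $\chi(\tau)=\chi(\tau')=0$ and $\omega(\tau)=\omega(\tau')=\pm1$. Starting from the reverse cyclic order changes this sign. So we may assume that $\sigma_{13}\,\omega(\tau)=\sigma$.

For $k\ge0$ put
$$x_k=v(\tau^ks_{13}),\qquad y_k=\min\{v(\tau^ks_{12}),v(\tau^ks_{34})\}.$$
Let $z_k$ be the least value of $v(\tau^ks)$, where $s$ ranges over the mixed faces of type other than $13$ in our three cubes. By (1) and the choice of $\sigma$, there are constants $c$ and $0\le\sigma'<\sigma$ with
$$x_k=x_0-\sigma k,\qquad z_k\ge-c-\sigma'k .$$
The first cube gives $x_k\ge\min\{y_k,z_k\}$. Since $v(\tau^k\tau's_{12})=v(\tau^{k+1}s_{12})$, the other two cubes give
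$$y_{k+1}\ge\min\{x_k,y_k,z_k\}=\min\{y_k,z_k\}.$$
Hence $x_k\ge\min\{y_0,z_0,\dots,z_k\}$. As $y_0\ge0$, this is impossible for large $k$. So $v=\infty$ on all mixed faces.

It follows that the two pure faces of any cube have the same value of $v$. The cubes above then show that $v(\tau^ks_{34})$ does not depend on $k$. Since $\Pi$ is generated by $\tau$ and $\ker\omega$, we have $v>-\infty$ on all pure faces on $(d,e)$. Moreover, if $v=\infty$ on one of them, then $v=\infty$ on all.

*Step 3. Pure faces.* Picture $Y$ as a cylinder with the three holes $d,e,f$ on the equator. The vertical loops form a hexagon
$$h=\alpha_d\,\beta_e\,\alpha_f\,\beta_d\,\alpha_e\,\beta_f .$$
Fill the hole $f$ with the other 3-holed sphere, placing its two remaining holes on the equator. This gives a cube on $(d,e)$. Number its holes so that 1 and 3 are the holes $d$ and $e$ of $Y$.

Use the modified mixed faces $(\alpha_2,\alpha_f;\beta_1,\beta_3)$ and $(\alpha_1,\alpha_3;\beta_4,\beta_f)$ to replace $\alpha_f$ by $\alpha_2$ and $\beta_f$ by $\beta_4$. Then $h$ becomes $\alpha_1\beta_3\alpha_2\beta_1\alpha_3\beta_4$, which bounds the union of the faces $s_{12}$ and $s_{23}$. By steps 1 and 2,
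$$v(h)=v(s_{12})>-\infty .$$

The face $s_{12}$ does not change when the hole $d$ passes below the hole $e$. So this move does not change $v(h)$. Using cubes on $(d,f)$, we see that passing $d$ below $f$ does not change $v(h)$ either. These two moves take $d$ once around the cylinder. They replace $h$ by $gh$, where $g$ pushes $p$ along $\alpha_d$. Since $\chi(g)\ne0$, we conclude that $v(h)=\infty$. Therefore $v=\infty$ on the pure faces on both $(d,e)$ and $(d,f)$.

*Step 4. The given square.* Write it as $(\alpha^*_1,\alpha^*_2;\beta^*_1,\beta^*_2)$, and let $(\alpha,\alpha';\beta,\beta')$ be a face with the same splitting. The square is a consequence of the modified faces $(\alpha,\alpha^*_i;\beta,\beta^*_j)$. We include these and the $(\alpha,\alpha_i^*;\beta,\beta')$ in $\mathcal O$, and step 1 gives $v=\infty$ on all of them.

The modified faces used in steps 3 and 4 were chosen without reference to $v$, so $\mathcal O$ is well defined. $\square$

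3.6. We now prove proposition 3.1.

The group $P$ is generated by pushes along finitely many $p$-loops and $q$-loops. Pushes along adjacent vertices of $\mathcal G$ commute. So $\chi\in\Sigma^1(P)$ by lemma 3.3 and fact 3.

The stabilizer in $\mathcal T$ of a vertex $\alpha$ of $\mathcal G$ has the push along $\alpha$ in its center. It meets $P$ in $\mathbf Z\times\pi_1(S-\alpha)$, and its image in $\mathcal I_2$ is free. So it is a directed union of finitely presented groups containing that push. We form approximations $G_0$ from these groups and from finitely generated edge groups containing a central push. By facts 2 and 4, $\chi\in\Sigma^2(G_0)$.

By lemmas 3.3 and 3.5, the inclusion $P\to\mathcal T$ factors through a group $G=G_0/\langle\!\langle r_1,\dots,r_k\rangle\!\rangle$, where the $r_i$ represent a closed set. Enlarge $G_0$ so that the finitely many equations expressing closedness hold in it. By iterating these equations, we see that for every $c$ the kernel of $G_0\to G$ is generated by conjugates $gr_ig^{-1}$ with $\chi(g)\ge c$.

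We claim that $\chi\in\Sigma^2(G)$. Let $X$ be a Cayley complex of $G_0$, and form the Cayley complex $X'$ of $G$ by adding the relators $r_i$. A loop in $X'_{\ge0}$ based at 1 lifts to a path in $X_{\ge0}$ from 1 to an element of the kernel. Write that element as a product of conjugates $gr_i^{\pm1}g^{-1}$ with $\chi(g)$ large, and represent each $g$ by a path in $X_{\ge0}$. This gives a second path in $X_{\ge0}$ with the same end points, whose image is null-homotopic in $X'_{\ge0}$. The two paths are homotopic in $X_{\ge c_0}$ for a fixed $c_0$. This proves the claim.

By fact 1, there is an open cone of homomorphisms $\xi':H_1(S)\to\mathbf R$ for which $\xi'\psi$ lies in both $\Sigma^1(P)$ and $\Sigma^2(G)$. The $Sp(4,\mathbf Z)$-orbit of any $y\ne0$ meets this cone. Indeed, if $x$ is an integral vector of the cone with $\langle y,x\rangle\ne0$, then $t_x^ny$ lies in the cone for a suitable $n$. So finitely many translates of the cone cover all non-zero $\xi'$. Conjugating by elements of $\mathcal M$, we obtain finitely many factorizations $P\to G^i\to\mathcal T$ of the inclusion, such that each non-zero $\xi'\psi$ lies in $\Sigma^1(P)$ and in some $\Sigma^2(G^i)$.

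Let $J\subset\mathcal T$ be any finitely generated subgroup containing the images of all the $G^i$. Since $\mathcal I_2$ is free, $J=P\rtimes\Phi$ with $\Phi$ free of finite rank. The group $G^i*_PJ$ is a multiple HNN extension of $G^i$ over $P$, and it retracts onto $J$. By facts 4 and 5, every non-zero $\xi'\psi$ lies in $\Sigma^2(J)$. By fact 1, $J\cap\ker\psi$ is finitely presented. These groups exhaust $\mathcal I_b$. $\square$

## §4. The Complex of Cycles

4.1. Return to the surface of genus three, and fix a primitive class $x\in H$. An oriented multicurve is *reduced* if no non-trivial non-negative combination of its components is null-homologous. The *complex of cycles* $\mathcal B$ consists of the positively weighted reduced multicurves which represent $x$. We use the following facts from [BBM]; see also [HM].

The complex $\mathcal B$ is contractible. It has a cell for each multicurve $M$ which occurs, namely the convex polytope of non-negative weights on $M$ representing $x$. One moves in this cell by adding multiples of the boundaries of the *regions*, that is, the components of the complement of $M$. The dimension of the cell is the number of regions minus one. At a vertex, the components are homologically independent and the weights are integers.

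The *rank* of a cell is the rank of the subgroup of $H$ spanned by its components. It equals the first Betti number of the dual graph, so the genera of the regions add up to $3-\text{rank}$. No component of $M$ is separating. Let $\mathcal B'$ be the subcomplex of cells of rank at most 2.

**Proposition.** *The complex $\mathcal B'$ is connected and simply connected.*

4.2. The proof depends on a fact about the sphere with three red and three blue punctures. Let $\mathcal D$ be the full subcomplex of its curve complex spanned by the loops which bound a disc containing punctures of only one color.

**Lemma.** *The complex $\mathcal D$ is connected and simply connected.*

**Proof.** A vertex of $\mathcal D$ is a *red arc* (a loop around two red punctures, identified with the arc joining them), a *blue arc*, or a *middle loop* separating the two colors.

Fix the red points on the equator, which they divide into three segments. Let $X$ be the space of ordered triples of distinct blue points in their complement. Its fundamental group is the pure mapping class group of the six-punctured sphere. Let $X_i\subset X$ be the open set where no blue point lies on the $i$-th segment. The image of $\pi_1(X_i)$ is the stabilizer of that segment. So the components of the preimages of $X_1,X_2,X_3$ in the universal cover of $X$ correspond to the red arcs.

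The complement of their union is a closed submanifold of codimension 3, where each segment contains a blue point. So the union is simply connected, and hence so is the nerve $\mathcal N$ of this cover by connected open sets. An edge of $\mathcal N$ is a pair of red arcs meeting only in one common end point. A triangle is a triple of red arcs which form a circle.

Map $\mathcal N$ to $\mathcal D$ by sending each edge to the path through the middle loop which surrounds the two arcs. For a triangle, one side of the circle contains at least two blue points. A blue arc on that side is adjacent to all six vertices in the image of the boundary. So the map extends over the triangles.

It remains to see that this map is onto on $\pi_1$. No two blue arcs are adjacent. The link of a blue arc is connected: shrink the arc to a point and repeat the construction above with two blue points. So every cycle can be pushed off the blue arcs. Finally, any two red arcs inside a middle loop are joined by a path in $\mathcal N$ of arcs inside that loop, because the Farey graph is connected. $\square$

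4.3. We prove proposition 4.1.

The sum of the weights is an affine function on each cell of $\mathcal B$. We call it the *weight*, and call a cell *horizontal* if the weight is constant on it. The *top face* of a cell is the face where the weight is largest.

We first show that a cell whose top face lies in $\mathcal B'$ is itself in $\mathcal B'$. Let $v$ be a vertex of the top face; it has at most two components. Every other component of the cell appears on an edge at $v$. If that edge is not in the top face, the weight decreases along it. This is possible only if $v$ has two components $a,b$ and the edge replaces equal amounts of both by one new loop, of class $[a]+[b]$. So the rank is that of the top face.

Now build $\mathcal B$ from $\mathcal B'$ as follows. Take the horizontal cells $\sigma$ of rank 3, in order of weight and then of dimension, and add all cells with top face $\sigma$. Up to homotopy this cones off the join $\partial\sigma*L_\sigma$, where $L_\sigma$ is the link of $\sigma$ in the union of these cells. It suffices to show that this join is connected and simply connected.

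The regions of $\sigma$ are planar. Color each boundary component of a region red or blue, according as its orientation agrees with the boundary orientation or not. Since $\sigma$ is horizontal, each region has equally many of the two colors. The Euler characteristic of the surface is $-4$, so there is either one 6-holed sphere or two 4-holed spheres.

A new loop $c$ separates the region containing it. Giving it weight $\varepsilon$ changes the total weight by $\varepsilon(1\pm k)$, where $k$ is the excess of red over blue on one side of $c$, and the sign depends on the orientation of $c$. So the weight can decrease exactly when $|k|\ge2$, and then the orientation is determined. Adding any disjoint family of such loops to $\sigma$ gives a reduced multicurve, since the weights representing $x$ remain bounded. These families are therefore the simplices of $L_\sigma$.

For a 6-holed sphere, $\sigma$ is a vertex and $L_\sigma=\mathcal D$. For two 4-holed spheres, $\sigma$ is an edge and $L_\sigma$ is the join of two non-empty sets. Then $\partial\sigma*L_\sigma$ is the suspension of a connected graph. In both cases the join is connected and simply connected. $\square$

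## §5. Powers of a Dehn-twist

We now verify the hypothesis of proposition 2.1 for a simple loop of class $x$. Let $\mathcal E\subset\Gamma$ be the preimage of $\langle t_x\rangle$. We call the exponent of $t_x$ the *height*; it is a homomorphism $\mathcal E\to\mathbf Z$ with kernel $\mathcal I$. The group $\mathcal E$ acts on $\mathcal B'$.

5.1. Call a subgroup $G\subset\mathcal E$ *fibered* if it contains an element of height one and $G\cap\mathcal I$ is finitely generated. Call it *locally fibered* if it is a directed union of fibered subgroups. For example, a subgroup with a central element of height one is locally fibered. If two fibered subgroups share an element of height one, then they generate a fibered subgroup.

**Lemma.** *Suppose that $G\subset\mathcal E$ acts on a connected graph with locally fibered vertex stabilizers, and that each edge is fixed pointwise by an element of $G$ of height one. Then $G$ is locally fibered.*

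**Proof.** Let $\tau\in G$ have height one and fix a vertex $v$, and let $g_1,\dots,g_r\in G\cap\mathcal I$. Take a finite connected subgraph containing $v$ and all the $g_jv$. For each of its edges choose an element of height one fixing it. At each of its vertices choose a fibered subgroup of the stabilizer containing the elements chosen for the adjacent edges. We also require it to contain $\tau$ at $v$ and $g_j\tau g_j^{-1}$ at $g_jv$.

These subgroups generate a fibered group $G'$. Since $\tau^{\pm1}g_j\tau^{\mp1}g_j^{-1}\in G'\cap\mathcal I$, the finitely generated group $\langle G'\cap\mathcal I,g_1,\dots,g_r\rangle$ is normalized by $\tau$. So $\tau$ and the $g_j$ lie in a fibered subgroup of $G$. $\square$

5.2. A region with two boundary components has positive genus. Using this and §4.1, we can list the cells of $\mathcal B'$ by their dual graphs. Below, a primed loop is homologous to the unprimed one.

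- The vertices are the loops $c$ of class $x$ and the non-separating pairs $\{a,b\}$ with $x=k[a]+l[b]$, where $k,l>0$.
- The edges are of three kinds: pairs $\{c,c'\}$ of class $x$; triples whose classes have the form $y,z,y+z$; and triples $\{a,a',b\}$. We call the last kind *$b$-edges*.
- Each 2-cell has as dual graph a theta graph with one edge subdivided. So it contains loops of classes $y,z,y+z$.

If $\langle y,z\rangle=0$, then
$$t_{ky+lz}=t_y^{k^2-kl}\,t_z^{l^2-kl}\,t_{y+z}^{kl}.\tag{2}$$
So for each cell other than a vertex $\{a,b\}$ or a $b$-edge, some product of Dehn-twists on its components has height one. A $b$-edge is also fixed by an element of height one, since its region containing the two sides of $b$ is a 4-holed sphere which contains a loop of class $[a]+[b]$.

The group $\mathcal E$ acts trivially on $x^\perp$. So the stabilizer of a cell preserves the class of each component. It cannot exchange two homologous components, because it would then exchange the two sides of their union. Thus it fixes every component, and there are no inversions.

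**Lemma.** *The stabilizer in $\mathcal E$ of a vertex $\{a,b\}$ is locally fibered.*

**Proof.** Cutting along $a\cup b$ gives a torus with two red and two blue holes, colored as in §4.3. Consider the bipartite graph of arcs joining the red holes and arcs joining the blue holes, with edges for disjoint pairs. Each such arc determines a loop of class $\pm([a]+[b])$. By (2), its stabilizer has a central element of height one which fixes the adjacent edges. So by lemma 5.1 it suffices to show that the graph is connected.

Regard the holes as punctures. By the usual surgery, any two red arcs are joined by a sequence of red arcs in which consecutive arcs have disjoint interiors. Two consecutive arcs form a simple loop. If it does not separate the blue punctures, some blue arc misses both. If it does separate them, take a third red arc through the handle on one side. It forms a non-separating loop with each of the two arcs, and the first case applies. $\square$

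5.3. We now modify the 1-skeleton of $\mathcal B'$ to remove the $b$-edges. For each loop $b$, consider the graph formed by all the $b$-edges. For each component $Z$ of this graph, delete the edges of $Z$ and add a new vertex $(b,Z)$ joined to all the vertices of $Z$. Let $\mathcal Y$ be the resulting connected graph. The group $\mathcal E$ acts on it without inversions.

**Lemma.** *(a) All stabilizers of vertices and edges of $\mathcal Y$ are locally fibered.*

*(b) The stabilizer in $\mathcal I$ of each vertex is contained in some $\mathcal I_b$.*

*(c) Every cycle of $\mathcal Y$ is a consequence of cycles which are fixed pointwise by elements of height one.*

**Proof.** The stabilizer of a new vertex $(b,Z)$ is locally fibered by lemmas 5.1 and 5.2, applied to its action on $Z$. A new edge has the same stabilizer as its old end point. The remaining cases of (a) were treated in §5.2. Part (b) is clear.

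Map the 1-skeleton of $\mathcal B'$ to $\mathcal Y$ by sending each edge of $Z$ to the path of length two through $(b,Z)$. Since each $Z$ is connected, this map is onto on $\pi_1$. By proposition 4.1, all cycles of $\mathcal Y$ are consequences of the images of the boundaries of the 2-cells. These are fixed by elements of height one, by (2). $\square$

5.4. We finish the proof of the theorem.

Let $c$ have class $x$, let $(\varphi,D_c)\in\mathbb A$, and let $E\subset R$ be finite. The finitely presented group $(F\rtimes_\varphi\mathbf Z)/\langle\!\langle E\rangle\!\rangle$ maps onto $\mathcal E$. Apply §3.2 to the action on $\mathcal Y$. By lemma 5.3, this map factors through a group
$$\mathcal E'=\mathcal E_0/\langle\!\langle r_1,\dots,r_k\rangle\!\rangle ,$$
where $\mathcal E_0$ is the fundamental group of a finite graph of fibered groups, and each $r_i$ represents a cycle fixed by an element of height one. A suitable lift of that element to $\hat{\mathcal E}$ commutes with $r_i$. After enlarging $\mathcal E_0$, we may assume that each $r_i$ commutes with an element of height one in $\mathcal E_0$.

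Let $N_0\subset\mathcal E_0$ and $N\subset\mathcal E'$ be the kernels of the height. The height is onto on every vertex and edge group. So $N_0$ is the fundamental group of the same finite graph, with each group replaced by its intersection with $\mathcal I$. These intersections are finitely generated. Each $r_i$ has the same conjugacy class in $N_0$ as in $\mathcal E_0$. Hence $N$ is the quotient of $N_0$ by just $k$ relations.

By lemma 5.3(b) and proposition 3.1, each vertex group of $N_0$ lies in a finitely presented subgroup of $\mathcal I$. Replace it by that subgroup, keeping the edge groups and the $k$ relations. We obtain a finitely presented group $Q$ and a factorization of the projection
$$F\to N\to Q\to\mathcal I .$$
The first map kills $\varphi^n(E)$ for all $n$.

The group $\mathcal I$ is the direct limit of the groups $F/\langle\!\langle E'\rangle\!\rangle$ over the finite sets $E'\subset R$. Since $Q$ is finitely presented, the map $Q\to\mathcal I$ lifts to one of them. After enlarging $E'$, the composition $F\to Q\to F/\langle\!\langle E'\rangle\!\rangle$ is the natural projection. Therefore $\varphi^n(E)\subset\langle\!\langle E'\rangle\!\rangle$ for all $n$. By proposition 2.1, $\mathcal I$ is finitely presented. $\square$

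5.5. **Remarks.**

1. Any subgroup of $\Gamma^*_{3,0}$ which contains $\mathcal I_3$ and has finitely presented image in $Sp(6,\mathbf Z)$ is now seen to be finitely presented. Examples are the stabilizer of a homology class and the stabilizer of a Lagrangian subgroup.

2. The proof does not give an explicit presentation. It would be interesting to find one, either on Johnson's generators or on a finite set of hyperelliptic involutions.
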